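\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gF}{\mathfrak{F}}
\newcommand{\gf}{\mathfrak{f}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gin}{\Gamma^{\rm in}}
\newcommand{\Gout}{\Gamma^{\rm out}}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
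\newtheorem{remark}[theorem]{Remark}

\title[Infinite equilibrium states of Coulomb matter]{Local bounds and infinite equilibrium states for quantum Coulomb matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider electrons and nuclei with Coulomb forces in a large container, in the grand-canonical ensemble, at any temperature and any chemical potentials. We prove that the number of particles, the kinetic energy and the electrostatic potential in any unit ball are controlled by the excess free energy of the state, uniformly in the container. For Gibbs states and ground states this gives a Ruelle-type bound: a unit ball holds $n$ particles with probability at most $Ce^{-cn^{4/3}}$. We deduce the existence of infinite equilibrium states with correlation functions of all orders, and we show that their smooth charge fluctuations are sub-extensive.
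\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study ordinary matter, that is, quantum electrons and nuclei in a bounded region $\Omega\subset\R^3$ with the Hamiltonian
\begin{equation}\label{eq:H}
\boxed{H=\sum_i\Big(-\frac{\Delta_i}{2m_i}-\mu_i\Big)+\sum_{i<j}\frac{z_iz_j}{4\pi|x_i-x_j|}.}
\end{equation}
Here $m_i$, $z_i$ and $\mu_i$ are the mass, charge and chemical potential of the $i$th particle, and the number of particles is free. The equilibrium state is $e^{-H/T}/\Tr e^{-H/T}$ at temperature $T>0$, and a ground state of $H$ at $T=0$.

Two fundamental theorems are known about this system. Its energy is bounded from below by a constant times the number of particles~\cite{DysLen,LieThi}, and its free energy per unit volume converges as $\Omega\nearrow\R^3$~\cite{LieLeb,HLS}. Both concern quantities summed over the whole container. They leave open the corresponding problem for the \emph{state}:
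\begin{quote}\it
Does the number of particles in a fixed ball have moments bounded independently of $\Omega$? Is there an infinite system in equilibrium, with finite correlation functions, obtained in the limit $\Omega\nearrow\R^3$?
\end{quote}
Averaging over translations does not settle this. After averaging, stability of matter bounds the moment of order $5/3$ of the local number of particles, which is not enough to make the two-point function locally integrable. In this paper we answer both questions positively, with no restriction on the temperature or on the chemical potentials.

\subsubsection*{\textbf{Short-range interactions}}
For classical particles with a superstable interaction that is integrable at infinity, the problem was solved by Ruelle~\cite{Ruelle}. His local bounds are the standard route to infinite Gibbs states outside of perturbative regimes. They were extended to quantum systems in~\cite{ENP,Park84,Park85}.

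These works use two hypotheses that fail for~\eqref{eq:H}. The first is that $n$ particles in a unit ball have an interaction energy at least of order $n^2$. This is false for a neutral cluster. The second is that the potential created in a ball by distant particles can be bounded in terms of their number. For the Coulomb potential the resulting sum diverges like the square of the diameter of $\Omega$, and only screening can make the potential finite.

\subsubsection*{\textbf{Coulomb interactions}}
Infinite-volume correlation functions were constructed by Fr\"ohlich and Park~\cite{FroPar1,FroPar2} for a class of systems invariant under charge conjugation, and by Brydges and Federbush~\cite{BryFed} for dilute classical plasmas. Real matter has no such symmetry. It has been analyzed in limits of low density and low temperature~\cite{Fefferman,CLY}. The theory of sum rules and charge fluctuations~\cite{MarYal,Martin} takes the existence of the infinite system, and some decay of its correlations, as hypotheses. We refer to the review~\cite{BryMar}.

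For \emph{classical} particles of \emph{one sign} in a background, local laws are now known at all temperatures~\cite{ArmSer,Thoma,PeiSer}; see also~\cite{Lewin22}. Infinite ground states are also well understood in Thomas-Fermi-type models~\cite{LieSim,CLL}, where the potential solves an elliptic equation. To our knowledge, no local bound uniform in the volume was available for the equilibrium states of~\eqref{eq:H} at general values of the parameters.

\subsubsection*{\textbf{Main contributions}}
Our starting point is the work of Lewin and Nam~\cite{LewNam} on the Gross-Pitaevskii equation at positive density. They turn Ruelle's argument into a substitute for the maximum principle, based on energy comparison alone. One localizes with the IMS formula, keeps a positive term that grows faster than the mass, and closes the estimate on the worst ball in space. They also use that a ground state cannot gain energy by adding mass, which bounds its mean-field potential from below.

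We carry out this scheme for many-body states and for a non-integrable interaction. We compare a state with two local modifications of itself.
\begin{itemize}
\item We \emph{remove} a small fraction of the particles near a point. If $e$ is the local energy density and $v$ is the mean square of the electrostatic potential, this bounds $e$ by $\Delta v$, up to lower order terms.
\item We empty a small ball, \emph{measure} the potential there, and \emph{insert} charges of the opposite sign. This bounds $v$ by $e$ inside the container.
\end{itemize}
The two bounds are combined by means of a slowly varying weight that is harmonic outside of the container. The remaining errors are linear in the number of particles, and the Pauli principle absorbs them on the worst ball.

The outcome is an inequality valid for \emph{all} states, in which the only global quantity is the excess free energy. We can therefore apply it to the equilibrium state conditioned on a rare event, and this is how we reach moments of every order.

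Several tools come from elsewhere. Localization in Fock space and the subadditivity of the entropy are used as in~\cite{HLS,Lewin11}. The singularity of the attraction is treated with a version of Baxter's inequality~\cite{Baxter}, derived from the decomposition into balls of~\cite{FefLla,HaiSei}. Weighted removal of particles is related to the multiplier method of Benguria and Lieb~\cite{Lieb84}. That screening bounds the potential in a universal way is the principle behind the Sommerfeld-type estimates of~\cite{Solovej}. Our tail estimate is in the spirit of Agmon's method~\cite{Agmon}.

The results are stated in Section~\ref{sec:results}. The local bounds are proved in Section~\ref{sec:local}, and their consequences in Sections~\ref{sec:container} and~\ref{sec:limit}.

\section{Main results}\label{sec:results}

\subsection{The model}

\begin{assumption}[Particles]\label{ass:part}
There are finitely many species $\alpha$. Each has a charge $z_\alpha\neq0$, a mass $m_\alpha>0$, a number $s_\alpha\geq1$ of spin states and a chemical potential $\mu_\alpha\in\R$, and consists of bosons or of fermions. Charges of both signs occur, and all the species with $z_\alpha<0$ are fermions.
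\end{assumption}

We call the negative particles \emph{electrons} and the positive ones \emph{nuclei}.

\begin{assumption}[Container]\label{ass:dom}
The set $\Omega\subset\R^3$ is open and bounded. For every $x\in\Omega$ there is a point $y$ with $|x-y|\leq\ell$ and $B(y,1)\subset\Omega$.
\end{assumption}

Here $\ell\geq2$ is fixed once and for all. Balls of radius at least $1$ and cubes of side at least $2$ are allowed, and the boundary need not be smooth. We also fix $T_0>0$ and take $T\in[0,T_0]$. Throughout, \emph{the constants $C,c>0$ depend only on the data in Assumption~\ref{ass:part}, on $\ell$ and on $T_0$}, unless indicated otherwise.

The Hilbert space $\gF_\Omega$ is the tensor product of the Fock spaces over the $L^2(\Omega,\C^{s_\alpha})$. We write $\cN_\alpha$ for the number operators, $\cN=\sum_\alpha\cN_\alpha$, and
$$H=\cT+W-\sum_\alpha\mu_\alpha\cN_\alpha,$$
where $\cT$ is the kinetic energy with Dirichlet boundary conditions and $W$ is the Coulomb energy. By a \emph{state} we mean a density matrix $\Gamma$ on $\gF_\Omega$ that commutes with the $\cN_\alpha$ and satisfies $\Tr(\cT+\cN^p)\Gamma<\infty$ for all $p$. With $S(\Gamma)=-\Tr\Gamma\log\Gamma$, its free energy and its \emph{excess free energy} are
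\begin{equation}\label{eq:excess}
\boxed{\cF(\Gamma)=\Tr H\Gamma-TS(\Gamma),\qquad \delta(\Gamma)=\cF(\Gamma)-\inf\cF\geq0.}
\end{equation}
An \emph{equilibrium state} is a state with $\delta(\Gamma)=0$. Equilibrium states exist for all values of the parameters (Lemma~\ref{lem:finite}). For $T>0$ the only one is the Gibbs state.

A state defines a probability $\bP$ on configurations of particles, with expectation $\bE$. We denote by $N(B)$ the number of particles in a set $B$, and by $N^-(B)$ and $N^+(B)$ the numbers of electrons and of nuclei. The \emph{charge} and the \emph{electrostatic potential} of a configuration are
$$q=\sum_iz_i\delta_{x_i},\qquad h=G*q,\qquad G(x)=\frac1{4\pi|x|}.$$
We write $q(f)=\int f\,\rd q$, and we note that $h\in L^2_{\rm loc}(\R^3)$. Finally, $\rho$ is the total density of particles and $\tau$ is the kinetic energy density. For a wave function $\Psi$ the latter is defined by $\int f\tau=\sum_i(2m_i)^{-1}\int f(x_i)|\nabla_i\Psi|^2$.

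\subsection{Local bounds}
Our main estimate is a local form of the stability of matter.

\begin{theorem}[Local bounds]\label{thm:local}
Under Assumptions~\ref{ass:part} and~\ref{ass:dom}, we have for every state $\Gamma$ and every $y\in\R^3$
\begin{equation}\label{eq:main}
\boxed{\int_{B(y,1)}\tau+\bE\,N(B(y,1))^{\frac53}+\bE\int_{B(y,1)}h^2\leq C\big(1+\delta(\Gamma)\big).}
\end{equation}
\end{theorem}

At $T=0$ this is an operator inequality: $H-\inf\sigma(H)$ dominates a multiple of the three local quantities, up to a constant independent of the volume. At $T>0$, the excess $\delta(\Gamma)$ is $T$ times the entropy of $\Gamma$ relative to the Gibbs state. Note that $h$ is the full potential of all the particles in $\Omega$, with no cutoff and no constant subtracted. The proof is in Section~\ref{sec:local}.

For equilibrium states we obtain the following analogue of Ruelle's bounds.

\begin{theorem}[Equilibrium states in a container]\label{thm:ruelle}
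Under Assumptions~\ref{ass:part} and~\ref{ass:dom}, let $\Gamma$ be an equilibrium state and $y\in\R^3$.

\smallskip\noindent{\rm (i)} For all $n\geq0$,
\begin{equation}\label{eq:tail}
\bP\big(N(B(y,1))\geq n\big)\leq Ce^{-cn^{4/3}}.
\end{equation}

\smallskip\noindent{\rm (ii)} For all $f\in C^2_c(\R^3)$ and $R\geq1$,
\begin{equation}\label{eq:screening}
\bE\bigg(\sum_iz_i\,f\Big(\frac{x_i-y}R\Big)\bigg)^2\leq C_f\,R^2,
\end{equation}
where $C_f$ also depends on $f$.

\smallskip\noindent{\rm (iii)} If $T>0$ and $B(y,1)\subset\Omega$, the expected number of particles of each species in $B(y,1)$ is at least $c\,e^{-C/T}$.
\end{theorem}

By (i), the local number of particles has exponential moments of all orders, uniformly down to $T=0$. Part (ii) is a screening property. For independent charges the variance would be of order $R^3$. Thus the charge is \emph{hyperuniform} in every phase of the system, with no hypothesis on the decay of correlations. Parts (i) and (ii) are proved in Section~\ref{sec:container}, and (iii) in Section~\ref{sec:limit}.

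At $T=0$ our argument also covers classical nuclei. Place nuclei of given species at distinct points $\mathbf R=(R_1,\dots,R_K)$ of $\Omega$. Let $\cE(\mathbf R)$ be the lowest energy of~\eqref{eq:H} without the nuclear kinetic energy, minimized over the numbers of electrons. Let $\cE_\Omega$ be the infimum of $\cE(\mathbf R)$ over $K$, the species and the positions.

\begin{corollary}[Separation of classical nuclei]\label{cor:BO}
Under Assumptions~\ref{ass:part} and~\ref{ass:dom}, every such configuration satisfies
$$\min_{j\neq l}|R_j-R_l|\geq\frac{c}{1+\cE(\mathbf R)-\cE_\Omega}.$$
\end{corollary}

In particular, the bond lengths in a Born-Oppenheimer ground state are bounded from below independently of the size of the sample. This is a preliminary to the crystallization problem for this model~\cite{BlaLew}. The proof is in Section~\ref{sec:BO}.

\subsection{Infinite equilibrium states}
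An \emph{infinite state} $\omega$ is a family of density matrices $\Gamma_B$ on $\gF_B$, indexed by the balls $B\subset\R^3$. We require that they commute with the $\cN_\alpha$, are compatible under partial traces, and satisfy $\Tr\cN^p\Gamma_B<\infty$ for all $p$. Such a state has reduced density matrices of all orders, and they are locally trace class.

A \emph{local observable} $A$ is a polynomial in the creation and annihilation operators $a_\alpha^*(f)$, $a_\alpha(f)$ with $f\in C^\infty_c(\R^3,\C^{s_\alpha})$. It is \emph{neutral} if each of its monomials preserves the total charge. For instance, $A$ may move a particle or create an atom.

The commutator $[H,A]$ involves the whole infinite system, so we define it by a limit. Fix a radial probability density $\psi\in C^\infty_c(B(0,1/4))$ and let $\psi_R=R^{-3}\psi(\cdot/R)$. Let $H_R$ be the Hamiltonian~\eqref{eq:H} with $G$ replaced by $G-G*\psi_R$. By Newton's theorem this interaction has compact support. Hence $[H_R,A]$ acts in a bounded region, and $\omega(A^*[H_R,A])$ is well defined (see Section~\ref{sec:limit}).

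\begin{definition}[Infinite equilibrium state]\label{def:inf}
An infinite state $\omega$ is an \emph{equilibrium state at temperature $T$} if, for every neutral local observable $A$, the limit below exists, is real, and satisfies
\begin{equation}\label{eq:EEB}
\lim_{R\to\infty}\omega\big(A^*[H_R,A]\big)\geq T\,\omega(A^*A)\log\frac{\omega(A^*A)}{\omega(AA^*)}.
\end{equation}
\end{definition}

The right side is $0$ if $T=0$ or $\omega(A^*A)=0$. This is the energy-entropy balance inequality, which characterizes KMS states when a time evolution is available~\cite[Thm.~5.3.15]{BraRob}. At $T=0$ it says that no neutral local perturbation lowers the energy, like the definition of infinite ground states in~\cite{LewNam}.

\begin{theorem}[Existence of infinite equilibrium states]\label{thm:infinite}
Let Assumption~\ref{ass:part} hold and $T\geq0$. Let $\Omega_n$ satisfy Assumption~\ref{ass:dom} with the same $\ell$, and contain $B(0,L_n)$ with $L_n\to\infty$. Let $\Gamma_n$ be an equilibrium state in $\Omega_n$.

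Then, along a subsequence, $\Gamma_n$ converges to an infinite equilibrium state $\omega$ in the following sense. For every ball $B$, the restriction of $\Gamma_n$ to $\gF_B$ and all its reduced density matrices converge in trace norm. The state $\omega$ satisfies {\rm (i)--(iii)} of Theorem~\ref{thm:ruelle} at every $y\in\R^3$. In particular, every species has positive density when $T>0$.
\end{theorem}

The proof is in Section~\ref{sec:limit}.

\begin{remark}
We do not claim that the limit is unique, and it should not be at a phase transition. We do not construct the time evolution of the infinite system. Our proof changes the number of particles of both signs, so it does not apply as it stands to the canonical ensemble or to prescribed nuclei.
\end{remark}

\section{Local bounds}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}. The two operations on states that we use, splitting and measuring, are recalled in Lemma~\ref{lem:oper} in the appendix.

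\subsection{The local energy}
Let $M\geq1$ be a parameter, to be fixed in Section~\ref{sec:closing}. Until then, constants depending on $M$ are denoted by $C_M$. We split the potential as
$$h=k+g,\qquad k=Y*q,\qquad Y(x)=\frac{e^{-M|x|}}{4\pi|x|},$$
so that
\begin{equation}\label{eq:kg}
-\Delta h=q,\qquad (-\Delta+M^2)k=q,\qquad -\Delta g=M^2k.
\end{equation}
Both $k$ and $\nabla g$ are in $L^2(\R^3)$, with norms at most $C_MN(\Omega)$. We define
\begin{equation}\label{eq:e}
\boxed{\gf=M^2k^2+|\nabla g|^2,\qquad e=\tau+\bE\,\gf,\qquad v=\bE\,h^2.}
\end{equation}
For every state, $e$ is integrable and the two numbers
$$\bar e=\sup_{y\in\R^3}\int_{B(y,1)}e,\qquad \bar\rho=\sup_{y\in\R^3}\int_{B(y,1)}\rho$$
are finite. The next lemma plays the role of superstability.

\begin{lemma}[The energy controls the number of particles]\label{lem:number}
For every state and every $y\in\R^3$,
$$\bE\,N(B(y,1))^{\frac53}\leq C_M\Big(1+\int_{B(y,4)}e\Big).$$
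In particular, $\bar\rho\leq C_M(1+\bar e)^{3/5}$.
\end{lemma}

\begin{proof}
Let $Q$ be the cube of side $4$ centered at $y$. The kinetic energy in $Q$ of $n$ identical fermions located in $Q$ is at least the sum of the first $n$ Neumann eigenvalues, hence at least $cn^{5/3}-C$. This gives $\bE\,N^-(Q)^{5/3}\leq C(1+\int_Q\tau)$.

Now take $0\leq f\leq1$ smooth, equal to $1$ on $B(y,1)$ and supported in $B(y,2)$. By~\eqref{eq:kg},
$$cN^+(B(y,1))\leq q(f)+CN^-(Q)\leq C_M\|k\|_{L^2(B(y,2))}+CN^-(Q).$$
The result follows since $5/3\leq2$ and $Q\subset B(y,4)$.
\end{proof}

\subsection{Localization of the Coulomb energy}
Fix a smooth radial function $\varphi:\R^3\to[0,\pi/2]$ with compact support in $B(0,1)$ and equal to $\pi/2$ on $B(0,1/2)$. Let $\chi=\sin\varphi$. For $y\in\R^3$ and $0<t\leq1$ we put $B=B(y,1)$ and
\begin{equation}\label{eq:theta}
\theta=t\,\chi(\cdot-y)^2,\qquad \eta=1-\theta,\qquad \kappa=\sqrt{1-\eta^2}.
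\end{equation}
Then $\kappa=\sqrt{t(2-\theta)}\,\chi(\cdot-y)$ is smooth, and
$$\theta\leq\kappa^2\leq2\theta,\qquad \|\theta\|_{C^2}\leq Ct,\qquad\|\kappa\|_{C^2}\leq C\sqrt t.$$
The functions $\sqrt\theta$ and $\sqrt\eta$ are Lipschitz, uniformly in $t$. We write $\eta_i=\eta(x_i)$ and $\kappa_i=\kappa(x_i)$.

If each particle is removed independently with probability $\theta(x_i)$, the Coulomb energy decreases on average by
$$W^{\rm lost}=\sum_{i<j}(1-\eta_i\eta_j)\,z_iz_j\,G(x_i-x_j).$$
We compare this with the short-range energy
$$W^\kappa=\sum_{i<j}\kappa_i\kappa_j\,z_iz_j\,Y(x_i-x_j),$$
which has the same singularity on the diagonal. The following lemma replaces the IMS formula for the interaction.

\begin{lemma}[Coulomb localization]\label{lem:coulomb}
For every configuration of distinct points and every $\lambda\in\R$,
\begin{multline}\label{eq:coulomb}
W^{\rm lost}\geq W^\kappa+\lambda\, q(\theta)+\frac12\int\theta\,\gf-\frac12\int(h-\lambda)^2\Delta\theta\\
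-Ct^2\int_B(h-\lambda)^2-\frac{Ct}M\int_B\gf-CM\,N(B).
\end{multline}
\end{lemma}

\begin{proof}
Consider the kernel
$$K(x,x')=\big(1-\eta(x)\eta(x')\big)G(x-x')-\kappa(x)\kappa(x')Y(x-x').$$
Since $\eta^2+\kappa^2=1$, we have
$$1-\eta(x)\eta(x')-\kappa(x)\kappa(x')=\tfrac12\big(\eta(x)-\eta(x')\big)^2+\tfrac12\big(\kappa(x)-\kappa(x')\big)^2.$$
Hence $K$ is continuous, with $K(x,x)=M\kappa(x)^2/(4\pi)$, and
\begin{equation}\label{eq:diag}
W^{\rm lost}-W^\kappa\geq\frac12\iint K\,\rd q\,\rd q-CM\,N(B).
\end{equation}
We bound $\iint K\,\rd q\,\rd q$ from below for $q\in C^\infty_c$. The bound then extends to point charges by mollification, because $K$ is continuous and $h$, $k$, $\nabla g$ converge in $L^2(B)$.

Let $\zeta\in C^\infty_c(B)$, $m\geq0$, and let $U$ be smooth with $(-\Delta+m^2)U=q$. Then
$$\zeta q=(-\Delta+m^2)(\zeta U)+r,\qquad r=2\nabla\zeta\cdot\nabla U+U\Delta\zeta=2\,{\rm div}(U\nabla\zeta)-U\Delta\zeta.$$
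Integration by parts gives
$$\int|\nabla(\zeta U)|^2=\int\zeta^2|\nabla U|^2-\int U^2\zeta\Delta\zeta,\qquad \int\zeta Ur=-\int U^2|\nabla\zeta|^2.$$
By the Sobolev inequality,
$$\langle r,(-\Delta+m^2)^{-1}r\rangle\leq8\|U\nabla\zeta\|_{L^2}^2+C\|U\Delta\zeta\|_{L^{6/5}}^2.$$
Expanding the square, we obtain
\begin{equation}\label{eq:zeta}
\big\langle\zeta q,(-\Delta+m^2)^{-1}\zeta q\big\rangle\leq\int\zeta^2\big(|\nabla U|^2+m^2U^2\big)+C\|\zeta\|^2_{C^2}\int_BU^2,
\end{equation}
with $C$ independent of $m$.

Now $1-\eta(x)\eta(x')=\theta(x)+\theta(x')-\theta(x)\theta(x')$, so that
$$\iint K\,\rd q\,\rd q=2\int\theta hq-\langle\theta q,G*\theta q\rangle-\langle\kappa q,Y*\kappa q\rangle.$$
The first term equals
$$2\lambda\,q(\theta)+2\int\theta|\nabla h|^2-\int(h-\lambda)^2\Delta\theta.$$
For the other two we use~\eqref{eq:zeta} with $(\zeta,m,U)=(\theta,0,h-\lambda)$ and $(\kappa,M,k)$. Since $2\theta-\theta^2=\kappa^2$, this gives
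\begin{multline*}
\iint K\,\rd q\,\rd q\geq2\lambda\,q(\theta)+\int\kappa^2\big(|\nabla h|^2-|\nabla k|^2-M^2k^2\big)-\int(h-\lambda)^2\Delta\theta\\
-Ct^2\int_B(h-\lambda)^2-Ct\int_Bk^2.
\end{multline*}
Finally, $-\Delta g=M^2k$ implies
$$\int\kappa^2\big(|\nabla h|^2-|\nabla k|^2-M^2k^2\big)=\int\kappa^2\,\gf-2\int k\,\nabla(\kappa^2)\cdot\nabla g.$$
We conclude with $\kappa^2\geq\theta$, the bound $k^2+|k||\nabla g|\leq2\gf/M$ and~\eqref{eq:diag}.
\end{proof}

The short-range energy is bounded from below by a one-body potential acting on the electrons. Let $d(x)$ be the distance from $x$ to the nearest nucleus in $B$, with $d=+\infty$ if there is none.

\begin{lemma}[A weighted Baxter inequality]\label{lem:baxter}
For every configuration of distinct points,
\begin{equation}\label{eq:baxter}
W^\kappa\geq-C\sum_{\text{\rm electrons }x_i\in B}\Big(\frac{\theta(x_i)}{d(x_i)}+1\Big).
\end{equation}
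\end{lemma}

\begin{proof}
We discard the particles outside of $B$, for which $\kappa_i=0$. We use the formula~\cite{FefLla,HaiSei}
$$Y(x-x')=\int_0^\infty\phi(r)\int_{\R^3}\1_{B(a,r/2)}(x)\1_{B(a,r/2)}(x')\,\rd a\,\rd r,$$
where
$$\phi(r)=\frac{8+8Mr+4M^2r^2+M^3r^3}{2\pi^2\,r^5}\,e^{-Mr}\leq\frac C{r^5}.$$
It can be checked by differentiating twice in $s=|x-x'|$, since the inner integral equals $\frac\pi{12}(r-s)_+^2(2r+s)$. Thus
\begin{equation}\label{eq:balls}
W^\kappa=\frac12\int_0^\infty\!\!\phi(r)\int_{\R^3}I_{B(a,r/2)}\,\rd a\,\rd r,\qquad I_b=\Big(\sum_{x_i\in b}\kappa_iz_i\Big)^2-\sum_{x_i\in b}\kappa_i^2z_i^2.
\end{equation}

If all the particles in the ball $b$ have the same sign, then $I_b\geq0$. Otherwise, let $Z_+$ and $Z_-$ be the sums of $\kappa_i|z_i|$ over the nuclei and over the electrons in $b$, and let $z_b$ be the largest $\kappa_i|z_i|$ in $b$. Then
\begin{equation}\label{eq:mixed}
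I_b\geq(Z_+-Z_-)^2-z_b(Z_++Z_-)\geq-\frac{z_b^2}4-2z_bZ_-\geq-3z_b^2\,N^-(b).
\end{equation}
For each electron $x_i$ in such a ball of diameter $r$, we have $r\geq d(x_i)$ and $z_b^2\leq C(\theta(x_i)+\min(1,r^2))$. The centers of the balls of diameter $r$ containing $x_i$ fill a volume $\pi r^3/6$. Hence this electron contributes at least
$$-C\int_{d(x_i)}^\infty\big(\theta(x_i)+\min(1,r^2)\big)\frac{\rd r}{r^2},$$
which proves~\eqref{eq:baxter}.
\end{proof}

\subsection{Removing particles}
Let $\Gin$ and $\Gout$ be the states obtained by splitting $\Gamma$ with the function $\theta$ in~\eqref{eq:theta}, as in Lemma~\ref{lem:oper}(i).

\begin{proposition}[Removal]\label{prop:remove}
Let $\lambda$ be a real function of the configuration with $\bE\lambda^2<\infty$. Then
\begin{multline}\label{eq:remove}
\delta(\Gout)\leq\delta(\Gamma)-\frac16\int\theta e+\frac{Ct}M\int_Be+\frac12\,\bE\int(h-\lambda)^2\Delta\theta\\
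+Ct^2\,\bE\int_B(h-\lambda)^2-\bE\big[\lambda\,q(\theta)\big]+CM(1+\bar\rho).
\end{multline}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:oper}(i),
\begin{equation}\label{eq:start}
\cF(\Gout)\leq\cF(\Gamma)-\Tr\cT\Gin-\bE\,W^{\rm lost}+TS(\Gin)+C\bar\rho.
\end{equation}
The last term accounts for the chemical potentials and the IMS error. We use one third of $\Tr\cT\Gin$ for each of the following three estimates.

First, $\Gin$ lives in $B$. By the Gibbs variational principle for the free gas in $B$,
$$TS(\Gin)\leq\Tr\Big(\frac\cT3+\cN\Big)\Gin+T\log\Tr_{\gF_B}e^{-(\cT/3+\cN)/T}\leq\frac13\Tr\cT\Gin+C(1+\bar\rho).$$
We have used that the logarithmic term is finite and non-decreasing in $T$.

Second, we recall the Lieb-Thirring inequality~\cite{LieThi}. For an operator $0\leq\gamma\leq1$ on $L^2(\R^3,\C^s)$, a potential $U\geq0$ and $\nu>0$, it states that
$$\Tr(-\nu\Delta-U)\gamma\geq-C_{s,\nu}\int U^{5/2}.$$
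We fix the positions of the nuclei. The conditional one-particle density matrix $\gamma$ of any species of electrons satisfies $0\leq\sqrt\theta\gamma\sqrt\theta\leq1$. We apply the inequality to $\sqrt\theta\gamma\sqrt\theta$ with $U=Cd^{-1}\1(d<1)$, for which $\int U^{5/2}\leq CN^+(B)$. After averaging over the nuclei, Lemma~\ref{lem:baxter} gives
$$\frac13\Tr\cT\Gin+\bE\,W^\kappa\geq-C\bar\rho.$$

Third, the inequality $|\nabla(\sqrt\theta\Psi)|^2\geq\frac12\theta|\nabla\Psi|^2-|\nabla\sqrt\theta|^2|\Psi|^2$ gives
$$\frac13\Tr\cT\Gin\geq\frac16\int\theta\tau-C\bar\rho.$$
Inserting these three bounds and Lemma~\ref{lem:coulomb} in~\eqref{eq:start}, we obtain~\eqref{eq:remove}.
\end{proof}

\subsection{Inserting particles}
Next we show that the potential cannot be large near the container, unless the local energy or the excess free energy is large. Let
$$\Omega_1=\{y\in\R^3:{\rm dist}(y,\Omega)<1\},\qquad L=2\ell+3.$$

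\begin{proposition}[Bound on the potential]\label{prop:insert}
For every state $\Gamma$ and every $y'\in\Omega_1$,
\begin{equation}\label{eq:insert}
\int_{B(y',1)}v\leq C_M\Big(1+\delta(\Gamma)+\bar\rho+\int_{B(y',L)}e\Big).
\end{equation}
\end{proposition}

\begin{proof}
By Assumption~\ref{ass:dom} there is a point $y$ with $|y-y'|\leq\ell+1$ and $B=B(y,1)\subset\Omega$. We introduce the smeared potential
$$\Phi=(\psi*h)(y)=\sum_iz_iu(x_i),\qquad u=(G*\psi)(\cdot-y).$$
The function $u$ is smooth, with $|\nabla u(x)|\leq C(1+|x-y|)^{-2}$. Write $h=k+g$ and apply Poincar\'e's inequality to $g$. This gives
\begin{equation}\label{eq:poincare}
\int_{B(y,r)}(h-\Phi)^2\leq C\int_{B(y,r)}\gf\qquad\text{for }1\leq r\leq\ell+2.
\end{equation}
Since $B(y',1)\subset B(y,\ell+2)\subset B(y',L)$, it is enough to prove that
\begin{equation}\label{eq:Phi}
\bE\,\Phi^2\leq C_M\big(1+\delta(\Gamma)+\bar\rho+e_B\big),\qquad e_B:=\int_Be.
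\end{equation}

\subsubsection*{Step 1. Making a hole.}
We take $t=1$ in~\eqref{eq:theta} and let $\Gamma'=\Gout$. This state has no particle in $B(y,1/2)$. We denote its expectation by $\bE'$.

For $f\in C^\infty_c(B)$ we have $q(f)=-\int(h-\Phi)\Delta f$. Hence~\eqref{eq:poincare} implies
\begin{equation}\label{eq:qlocal}
\bE\,q(\theta)^2+\bE\,q(\theta u)^2\leq Ce_B.
\end{equation}
Proposition~\ref{prop:remove} with $\lambda=\Phi$ then gives
\begin{equation}\label{eq:hole}
\delta(\Gamma')\leq\delta(\Gamma)+Ce_B+C\big(e_B\,\bE\,\Phi^2\big)^{\frac12}+CM(1+\bar\rho).
\end{equation}
The configuration in $\Gamma'$ is an independent thinning of the one in $\Gamma$. Given the latter, the mean value of $\Phi$ after thinning is $\Phi-q(\theta u)$. By Jensen's inequality and~\eqref{eq:qlocal},
\begin{equation}\label{eq:jensen}
\bE\,\Phi^2\leq2\,\bE'\Phi^2+Ce_B.
\end{equation}

\subsubsection*{Step 2. Measuring the potential.}
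Choose smooth real functions $F_j$, $j\in\Z$, supported in $(j-1,j+1)$, with $\sum_jF_j^2=1$ and $\sum_j|F_j'|^2\leq C$. Let
$$p_j=\bE'F_j(\Phi)^2,\qquad \Gamma_j=p_j^{-1}F_j(\Phi)\,\Gamma'F_j(\Phi),$$
where we only keep the indices with $p_j>0$. We apply Lemma~\ref{lem:oper}(ii). The IMS error is at most
\begin{equation}\label{eq:fourth}
C\,\bE'\sum_i|\nabla u(x_i)|^2\leq C\int\frac{\rho(x)\,\rd x}{(1+|x-y|)^4}\leq C\bar\rho.
\end{equation}
This is the point where the long range of the potential is overcome: the square of the Coulomb force is integrable at infinity. Moreover,
$$-\sum_jp_j\log p_j\leq\sum_jp_j|j|+\log\sum_{j\in\Z}e^{-|j|}.$$
We obtain
\begin{equation}\label{eq:measured}
\sum_jp_j\,\delta(\Gamma_j)\leq\delta(\Gamma')+C\Big(1+\bar\rho+\sum_jp_j|j|\Big).
\end{equation}

\subsubsection*{Step 3. Filling the hole.}
Let $j\neq0$ and pick a species $\alpha$ with $z_\alpha j<0$. For an integer $n\geq1$, choose $n$ disjoint cubes of side $cn^{-1/3}$ in $B(y,1/4)$, and put one particle of species $\alpha$ in a smooth bump in each of them. The (anti)symmetrized wave function has density at most $Cn$ and kinetic energy at most $Cn^{5/3}$. Its total energy is therefore at most $Cn^2$.

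We add these particles to $\Gamma_j$. The supports are disjoint, so the entropy does not change, the kinetic energies add up, and there is no exchange term. We then average the resulting free energy over the rotations of the new particles about $y$. For the configurations of $\Gamma_j$, the potential $h$ is harmonic in $B(y,1/2)$. Thus the averaged interaction with the new particles is $nz_\alpha$ times the expectation of $h(y)=\Phi$ in $\Gamma_j$. Since $|\Phi-j|<1$ in this state, and no state has a negative excess, we find
$$0\leq\delta(\Gamma_j)+Cn^2-|z_\alpha|\,n\,(|j|-1).$$
This also holds for $n=0$. We take for $n$ the integer part of a small multiple of $|j|$ and get $\delta(\Gamma_j)\geq cj^2-C$, for all $j$.

Together with~\eqref{eq:measured}, this yields
$$\bE'\Phi^2\leq2+2\sum_jp_jj^2\leq C\big(1+\delta(\Gamma')+\bar\rho\big).$$
We now use~\eqref{eq:hole} and~\eqref{eq:jensen}. As $\bE\,\Phi^2$ is finite, the term $(e_B\,\bE\,\Phi^2)^{1/2}$ can be absorbed, and~\eqref{eq:Phi} follows.
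\end{proof}

\subsection{Closing the estimates: Proof of Theorem~\ref{thm:local}}\label{sec:closing}
We write $\delta=\delta(\Gamma)$ and $V=\chi^2*v$.

\subsubsection*{Step 1. A differential inequality.}
We claim that for all $y\in\R^3$ and $0<t\leq1$,
\begin{multline}\label{eq:diffineq}
\frac16(\chi^2*e)(y)-\frac12\Delta V(y)\leq\frac CM\int_{B(y,1)}e\\
+\1_{\Omega_1}(y)\bigg(Ct\int_{B(y,1)}v+\frac{\delta+CM(1+\bar\rho)}t\bigg).
\end{multline}
For $y\in\Omega_1$ this is Proposition~\ref{prop:remove} with $\lambda=0$, divided by $t$, because $\delta(\Gout)\geq0$. For $y\notin\Omega_1$ the ball $B(y,1)$ contains no particle. Then $\tau=0$ in this ball, and $W^{\rm lost}=W^\kappa=N(B)=0$ in Lemma~\ref{lem:coulomb}. We take $\lambda=0$ in~\eqref{eq:coulomb}, divide by $t$, let $t\to0$ and take the expectation. This proves the claim.

\subsubsection*{Step 2. A weight adapted to the container.}
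Fix $y_0\in\R^3$ and $0<\eps\leq L^{-2}$. Let $f$ be the characteristic function of $B(y_0,\eps^{-1/2})$, and let $w\in\dot H^1(\R^3)$ be the solution of
\begin{equation}\label{eq:weight}
\boxed{-\Delta w+\eps\,\1_{\Omega_1}w=\eps f.}
\end{equation}
By the maximum principle,
$$\eps(-\Delta+\eps)^{-1}f\leq w\leq\eps\,G*f.$$
By scaling, it follows that $0<w\leq C$ everywhere and $w\geq c$ on $B(y_0,\eps^{-1/2})$, with universal constants. In particular $|\Delta w|\leq C\eps w$ on $\R^3$. Harnack's inequality~\cite[Thm.~8.20]{GilTru}, applied at the scale $\eps^{-1/2}$, gives a universal constant $C_0$ such that
\begin{equation}\label{eq:harnack}
w(x)\leq C_0\,w(x')\qquad\text{whenever }|x-x'|\leq\eps^{-1/2}.
\end{equation}

We have $w=G*\sigma$, where $\sigma=\eps f-\eps\1_{\Omega_1}w$ is bounded and compactly supported. Since $w>0$ at infinity, $\int\sigma\geq0$. This means that
\begin{equation}\label{eq:mass}
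\int_{\Omega_1}w\leq\int f=C\eps^{-3/2},
\end{equation}
\emph{independently of $\Omega$}.

Far from $\Omega$, the derivatives of order $j$ of $h$ are $O(N(\Omega)|x|^{-1-j})$. Hence $V\to0$ and $\Delta V=O(|x|^{-4})$ at infinity, so that $V=-G*\Delta V$. By Fubini's theorem,
\begin{equation}\label{eq:parts}
-\int w\,\Delta V=\int\sigma V=\eps\int fV-\eps\int_{\Omega_1}wV.
\end{equation}

\subsubsection*{Step 3. Absorption.}
We integrate~\eqref{eq:diffineq} against $w$, with $t=\eps$. By~\eqref{eq:harnack},
$$\int w\,(\chi^2*e)\geq c\int we,\qquad\int w(y)\int_{B(y,1)}e\;\rd y\leq C\int we,$$
and $\int we$ is finite. These constants depend neither on $M$ nor on $\eps$. We can therefore \emph{fix $M$} so large that the first term on the right of~\eqref{eq:diffineq} is absorbed. Using~\eqref{eq:mass}, \eqref{eq:parts} and $V(y)\leq\int_{B(y,1)}v$, we find
$$c\int we+\frac\eps2\int fV\leq C\eps\int_{\Omega_1}w(y)\int_{B(y,1)}v\;\rd y+C_\eps(1+\delta+\bar\rho).$$
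The potential now appears on the right only near the container, where Proposition~\ref{prop:insert} applies. With~\eqref{eq:harnack} and~\eqref{eq:mass} again, the right side is at most
$$C\eps\int we+C_\eps(1+\delta+\bar\rho),$$
where $C$ does not depend on $\eps$. We \emph{fix $\eps$} small enough to absorb the first term. Since $w\geq c$ and $f=1$ on $B(y_0,2)$, we arrive at
\begin{equation}\label{eq:almost}
\int_{B(y_0,1)}(e+v)\leq C(1+\delta+\bar\rho).
\end{equation}

\subsubsection*{Step 4. The worst ball.}
The center $y_0$ was arbitrary. Taking the supremum and using Lemma~\ref{lem:number}, we get
$$\bar e\leq C(1+\delta)+C(1+\bar e)^{3/5}.$$
Since $\bar e$ is finite, this implies $\bar e\leq C(1+\delta)$. Then Lemma~\ref{lem:number} and~\eqref{eq:almost} give~\eqref{eq:main}, as well as
\begin{equation}\label{eq:all}
\bar e+\bar\rho+\sup_{y\in\R^3}\int_{B(y,1)}v\leq C(1+\delta).
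\end{equation}
The proof of Theorem~\ref{thm:local} is complete.\qed

\begin{remark}\label{rmk:mass}
A lower bound on the kinetic energy of the nuclei was needed only to control the entropy in Proposition~\ref{prop:remove}. At $T=0$, all the statements of this section therefore remain true if $1/m_\alpha=0$ for the nuclei. In that case we still take states with wave functions in $H^1_0$.
\end{remark}

\section{Equilibrium states in a container}\label{sec:container}

\subsection{Tail estimate: Proof of Theorem~\ref{thm:ruelle}(i)}
Let $\Gamma$ be an equilibrium state. We consider the smooth counting function
$$X=\sum_i\chi\Big(\frac{x_i-y}2\Big)^2.$$
It satisfies $N(B(y,1))\leq X\leq N(B(y,2))$ and $\sum_i|\nabla_iX|^2\leq CX$. For real $n\geq1$ we put $P(n)=\bP(X\geq n)$.

Let $0<r\leq1$. Let $\vartheta$ be the continuous function equal to $0$ below $n$, equal to $\pi/2$ above $n+r$, and affine in between. We apply Lemma~\ref{lem:oper}(ii) to $F_0=\cos\vartheta(X)$ and $F_1=\sin\vartheta(X)$. The probability $p=\bE F_1^2$ satisfies
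$$P(n+r)\leq p\leq P(n).$$
Assume that $p>0$. The IMS error is at most $Cnr^{-2}P(n)$, and the entropy of $(p,1-p)$ is at most $p(1-\log p)$. Therefore
$$p\,\delta(\Gamma_1)\leq Cnr^{-2}P(n)+T_0\,p\,(1-\log p).$$

In the state $\Gamma_1$ we have $N(B(y,2))\geq n$ almost surely. Theorem~\ref{thm:local}, applied to $\Gamma_1$ and to finitely many unit balls, shows that $\delta(\Gamma_1)\geq c_1n^{5/3}$ for $n$ large enough. We choose $r=\Lambda n^{-1/3}$, with $\Lambda$ so large that $Cnr^{-2}\leq c_1n^{5/3}/4$. For large $n$ we have $r\leq1$ and
$$c_1n^{5/3}\,p\leq\frac{c_1}4n^{5/3}P(n)+T_0\,p\,(1-\log p).$$
If $p>P(n)/2$, this forces $T_0(1-\log p)\geq c_1n^{5/3}/2$. In all cases,
\begin{equation}\label{eq:recursion}
P\big(n+\Lambda n^{-1/3}\big)\leq\max\Big(\frac{P(n)}2,\;e^{1-cn^{5/3}}\Big)\qquad\text{for }n\geq n_0.
\end{equation}

Define $n_{j+1}=n_j+\Lambda n_j^{-1/3}$. The increments of $n_j^{4/3}$ lie between two positive constants, so that $cj\leq n_j^{4/3}-n_0^{4/3}\leq Cj$. After increasing $n_0$ we have $e^{1-cn_j^{5/3}}\leq2^{-j-1}$ for all $j\geq0$. By induction, \eqref{eq:recursion} gives $P(n_j)\leq2^{-j}$. Since $P$ is non-increasing, this proves~\eqref{eq:tail}.\qed

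\subsection{Charge fluctuations: Proof of Theorem~\ref{thm:ruelle}(ii)}
Let $f$ be supported in $B(0,r)$ with $r\geq1$, and let $f_R=f((\cdot-y)/R)$. We have $q(f_R)=-\int h\,\Delta f_R$. By the Cauchy-Schwarz inequality and Theorem~\ref{thm:local},
$$\bE\,q(f_R)^2\leq\|\Delta f_R\|_{L^2}^2\int_{B(y,rR)}v\leq\frac{\|\Delta f\|^2_{L^2}}R\,C(rR)^3,$$
which is~\eqref{eq:screening}.\qed

\subsection{Classical nuclei: Proof of Corollary~\ref{cor:BO}}\label{sec:BO}
We work at $T=0$ with infinite nuclear masses, as allowed by Remark~\ref{rmk:mass}. We take $t=1$ in~\eqref{eq:theta}. Let $D$ be the smallest distance between two nuclei in $B(y,1/4)$, with $D=+\infty$ if there are fewer than two.

We return to~\eqref{eq:balls}. A ball $b$ of diameter $r\leq r_0:=\min(1/4,1/M)$ that contains the closest pair lies in $B(y,1/2)$, where $\kappa=1$. If it contains no electron, then $I_b\geq c$. If it does, then $I_b\geq c-4z_b^2N^-(b)$ by~\eqref{eq:mixed}. For $2D\leq r\leq r_0$ the centers of these balls fill a volume at least $cr^3$, and $\phi(r)\geq cr^{-5}$. Hence we may add $c/D-C$ to the right side of~\eqref{eq:baxter}, at the price of increasing the constant there.

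The proof of Proposition~\ref{prop:remove} with $\lambda=0$ then has the additional term $-c\,\bE\,D^{-1}$ on the right of~\eqref{eq:remove}. By~\eqref{eq:all}, every state satisfies
\begin{equation}\label{eq:D}
\bE\,D^{-1}\leq C\big(1+\delta(\Gamma)\big).
\end{equation}

The energy of any state is at least $\cE_\Omega$. Given $\mathbf R$, take an electronic wave function whose energy is close to $\cE(\mathbf R)$, and put the nuclei in disjoint bumps shrinking to the points $R_j$. This provides states with $\delta(\Gamma)\leq\cE(\mathbf R)-\cE_\Omega+o(1)$. If $|R_j-R_l|<1/4$, we apply~\eqref{eq:D} with $y=R_j$ and pass to the limit. If $|R_j-R_l|\geq1/4$ there is nothing to prove.\qed

\section{Thermodynamic limit}\label{sec:limit}

\subsection{Commutators with local observables}
Let $A$ be a local observable whose test functions are supported in a ball $B=B(y,r)$ with $r\geq1$. It changes the number of particles by a bounded amount, and it is bounded by a power of $1+N(B)$.

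The same holds for $[H_R,A]$, with $B$ replaced by $B'=B(y,r+R)$. By Leibniz's rule and by taking adjoints, it suffices to check this for $A=a_\alpha^*(f)$. The commutator with the one-body terms is again a creation operator. The commutator with the interaction maps a wave function $\Psi$ to the (anti)symmetrization of
$$z_\alpha f(x)\sum_jz_j\,(G-G*\psi_R)(x-x_j)\,\Psi,$$
with the usual normalization. Since $G-G*\psi_R$ is in $L^2(\R^3)$ and supported in $B(0,R)$, this map is bounded by $C_{f,R}(1+N(B'))^{3/2}$. In particular, $\omega(A^*[H_R,A])$ is well defined for every infinite state.

The next lemma shows that the long-range part of the interaction has a small effect on neutral observables. We write $\langle\cdot\rangle$ for the expectation in $\Gamma$.

\begin{lemma}[Long-range part of the commutator]\label{lem:comm}
Let $\Gamma$ be an equilibrium state in a container $\Omega\supset B$ satisfying Assumption~\ref{ass:dom}, and let $R\geq4r$. If $A$ is neutral, then
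\begin{equation}\label{eq:comm}
\big|\langle A^*[H-H_R,A]\rangle\big|\leq\frac{C_A}R.
\end{equation}
If $A=a_\alpha^*(f)$, the left side is at most $C_A$. The constant $C_A$ does not depend on $\Omega$, and it does not change when $A$ is translated.
\end{lemma}

\begin{proof}
The operator $H-H_R$ is the pair interaction with the potential $G_R=G*\psi_R$, which satisfies $|G_R|\leq C/R$ and $|\nabla G_R|\leq C/R^2$. Let
$$\Phi_{\rm out}(x)=\sum_{x_j\notin B}z_jG_R(x-x_j).$$
We decompose
$$H-H_R=U_{\rm out}+q(B)\,\Phi_{\rm out}(y)+U.$$
Here $U_{\rm out}$ is the interaction among the particles outside of $B$, and
$$U=\sum_{x_i\in B}z_i\big(\Phi_{\rm out}(x_i)-\Phi_{\rm out}(y)\big)+\sum_{\substack{i<j\\x_i,x_j\in B}}z_iz_jG_R(x_i-x_j).$$
Functions of the outside configuration commute with $A$. If $A$ is neutral, so does $q(B)$, and then $[H-H_R,A]=[U,A]$.

We have
$$|U|\leq C\big(1+N(B)\big)^2\,\Theta,\qquad\Theta:=\frac1R+r\sup_B|\nabla\Phi_{\rm out}|,$$
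and $\Theta$ commutes with $A$. The function $\Phi_{\rm out}$ differs from $\psi_R*h$ by the contribution of the particles in $B$. Hence
$$\sup_B|\nabla\Phi_{\rm out}|\leq\frac C{R^4}\int_{B(y,R)}|h|+\frac{C\,N(B)}{R^2}.$$
By Theorems~\ref{thm:local} and~\ref{thm:ruelle}(i), we obtain $\bE\,\Theta^2\leq C_A/R^2$.

Now $\pm A^*UA\leq C_A(1+N(B))^p\,\Theta$ for some $p$. For the other term of the commutator, the Cauchy-Schwarz inequality gives
$$|\langle A^*AU\rangle|\leq\big\langle A^*A(1+N(B))^4A^*A\big\rangle^{\frac12}\big(C\,\bE\,\Theta^2\big)^{\frac12}.$$
All the moments of $N(B)$ are bounded by Theorem~\ref{thm:ruelle}(i), so~\eqref{eq:comm} follows.

For $A=a^*_\alpha(f)$ there is the additional term $z_\alpha\langle A^*A\,\Phi_{\rm out}(y)\rangle$. It is bounded in the same way, since $\bE\,\Phi_{\rm out}(y)^2\leq C_A$ by Theorem~\ref{thm:local}.
\end{proof}

Finally we recall why, in a container, every local observable supported in $\Omega$ satisfies
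\begin{equation}\label{eq:EEBfinite}
\langle A^*[H,A]\rangle\geq T\langle A^*A\rangle\log\frac{\langle A^*A\rangle}{\langle AA^*\rangle}.
\end{equation}
Write $\Gamma=\sum_jp_j|\Psi_j\rangle\langle\Psi_j|$ in a basis of eigenvectors of $H$ with fixed particle numbers and eigenvalues $E_j$. The vectors $A\Psi_j$ belong to the form domain of $H$. The left side equals
$$\sum_{j,l}p_j\,|\langle\Psi_l,A\Psi_j\rangle|^2\,(E_l-E_j).$$
At $T=0$ every term is non-negative. At $T>0$ we have $E_l-E_j=T\log(p_j/p_l)$, and~\eqref{eq:EEBfinite} is Jensen's inequality.

\subsection{Positive density: Proof of Theorem~\ref{thm:ruelle}(iii)}
Take $A=a_\alpha^*(f)$, where $f$ is a fixed normalized smooth function translated into $B(y,1)$. Lemma~\ref{lem:comm} with $R=4$, the bound on $[H_R,A]$ and Theorem~\ref{thm:ruelle}(i) give $\langle A^*[H,A]\rangle\leq C$.

Let $\nu=\langle AA^*\rangle$ be the occupation number of $f$. Then $\langle A^*A\rangle=1\pm\nu$. If $\nu\leq1/2$, the inequality~\eqref{eq:EEBfinite} implies
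$$\frac T2\log\frac1{2\nu}\leq C.$$
Thus $\nu\geq\frac12e^{-2C/T}$ in all cases. The expected number of particles of species $\alpha$ in $B(y,1)$ is at least $\nu$.\qed

\subsection{Existence of infinite states: Proof of Theorem~\ref{thm:infinite}}
We may take $T_0=T+1$.

\subsubsection*{Step 1. Compactness.}
Let $B$ be a ball, and let $\Gamma_{n,B}$ be the restriction of $\Gamma_n$ to $\gF_B$, for $n$ large. Its one-particle density matrices are the restrictions to $B$ of those of $\Gamma_n$. Let $\cT^{\rm Neu}_B$ be the kinetic energy on $\gF_B$ with Neumann boundary conditions. Then Theorem~\ref{thm:local} gives
$$\Tr\big(\cT_B^{\rm Neu}+\cN\big)\Gamma_{n,B}=\int_B(\tau_n+\rho_n)\leq C_B.$$
The operator $\cT^{\rm Neu}_B+\cN$ has a compact resolvent. Hence $(\Gamma_{n,B})_n$ is relatively compact in the trace norm.

By a diagonal argument, a subsequence converges for every ball $B$ to a density matrix $\Gamma_B$, and these limits are compatible. The states commute with $\cN$ and satisfy~\eqref{eq:tail}. Therefore
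\begin{equation}\label{eq:conv}
\Tr(1+\cN)^p\,\big|\Gamma_{n,B}-\Gamma_B\big|\to0\qquad\text{for every }p.
\end{equation}
This defines an infinite state $\omega$. The convergence~\eqref{eq:conv} implies that of all the reduced density matrices in $B$, in trace norm. It also allows us to pass to the limit in the three parts of Theorem~\ref{thm:ruelle}.

\subsubsection*{Step 2. The equilibrium condition.}
Let $A$ be a neutral local observable, and write $\langle\cdot\rangle_n$ for the expectation in $\Gamma_n$. By~\eqref{eq:conv} we have, for every fixed $R$,
$$\langle A^*[H_R,A]\rangle_n\to\omega(A^*[H_R,A]),$$
and similarly for $A^*A$ and $AA^*$. The bound~\eqref{eq:comm} is uniform in $n$, so the limits in $n$ and $R$ both exist and can be exchanged:
$$\lim_{R\to\infty}\omega\big(A^*[H_R,A]\big)=\lim_{n\to\infty}\langle A^*[H,A]\rangle_n.$$
The right side is real. The function $(a,b)\mapsto a\log(a/b)$ is lower semicontinuous on $[0,\infty)^2$. Hence~\eqref{eq:EEB} follows from~\eqref{eq:EEBfinite}.\qed

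\appendix
\section{States in Fock space}

We collect here the standard facts used above; see also~\cite{HLS,Lewin11}.

\begin{lemma}[Splitting and measuring]\label{lem:oper}
Let $\Gamma$ be a state.

\smallskip\noindent{\rm (i)} Let $\theta:\R^3\to[0,1]$ be such that $\sqrt\theta$ and $\sqrt{1-\theta}$ are Lipschitz. There are two states $\Gin$ and $\Gout$ with the following properties. Their configurations are obtained from that of $\Gamma$ by keeping each particle independently, with probability $\theta(x_i)$ and $1-\theta(x_i)$ respectively. Their one-particle density matrices are $\sqrt\theta\gamma\sqrt\theta$ and $\sqrt{1-\theta}\gamma\sqrt{1-\theta}$, where $\gamma$ is that of $\Gamma$. Moreover $S(\Gamma)\leq S(\Gin)+S(\Gout)$ and
$$\Tr\cT\Gin+\Tr\cT\Gout\leq\Tr\cT\Gamma+C\int\big(|\nabla\sqrt\theta|^2+|\nabla\sqrt{1-\theta}|^2\big)\rho.$$

\smallskip\noindent{\rm (ii)} Let $(F_j)$ be countably many real functions of the configuration, Lipschitz in each sector, with $\sum_jF_j^2=1$. Assume that $\sum_{i,j}|\nabla_iF_j|^2$ is bounded by a polynomial in $\cN$. Let $p_j=\bE F_j^2$ and $\Gamma_j=p_j^{-1}F_j\Gamma F_j$ when $p_j>0$, and assume that $-\sum_jp_j\log p_j<\infty$. Then
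$$\sum_jp_j\,\delta(\Gamma_j)\leq\delta(\Gamma)+C\,\bE\sum_{i,j}|\nabla_iF_j|^2-T\sum_jp_j\log p_j.$$
\end{lemma}

\begin{proof}
For (i), the isometry $f\mapsto\sqrt\theta f\oplus\sqrt{1-\theta}f$ of each one-particle space lifts to an isometry $J:\gF_\Omega\to\gF_\Omega\otimes\gF_\Omega$. We define $\Gin$ and $\Gout$ as the two partial traces of $J\Gamma J^*$. The configurations and the density matrices are read off from this definition. The entropy inequality is subadditivity, and the last inequality is the IMS formula for $\gamma$.

For (ii), the IMS formula gives
$$\sum_jp_j\Tr H\Gamma_j=\Tr H\Gamma+\bE\sum_{i,j}\frac{|\nabla_iF_j|^2}{2m_i}.$$
The map $J\Psi=\bigoplus_jF_j\Psi$ is an isometry. Deleting the off-diagonal blocks of $J\Gamma J^*$ does not decrease the entropy, so
$$S(\Gamma)\leq S\Big(\bigoplus_jp_j\Gamma_j\Big)=\sum_jp_jS(\Gamma_j)-\sum_jp_j\log p_j.$$
We combine the two relations and subtract $\inf\cF$.
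\end{proof}

\begin{lemma}[Equilibrium in a fixed container]\label{lem:finite}
Under Assumption~\ref{ass:part}, for every bounded open set $\Omega$,
$$H\geq c_\Omega\big(\cT+\cN^{5/3}\big)-C_\Omega.$$
In particular, $\cF$ is bounded from below and equilibrium states exist for all $T\geq0$.
\end{lemma}

\begin{proof}
We take $M=1$. In Fourier variables one checks that $\int\gf=\langle q,(G-Y)*q\rangle$. Hence
$$W=\sum_{i<j}z_iz_jY(x_i-x_j)+\frac12\int\gf-\frac1{8\pi}\sum_iz_i^2.$$
The proof of Lemma~\ref{lem:baxter} with $\kappa\equiv1$ bounds the first sum from below by $-C\sum d(x_i)^{-1}$. Here the sum runs over the electrons and $d$ is the distance to the nearest nucleus. The Lieb-Thirring inequality then gives
$$H\geq\frac12\cT+\frac12\int\gf-C\cN.$$
Covering $\Omega$ by unit balls and using Lemma~\ref{lem:number}, we also have $\cN^{5/3}\leq C_\Omega(1+\cT+\int\gf)$. This proves the lower bound, which remains valid for infinite nuclear masses.

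For finite masses, $H$ thus has a compact resolvent and $\Tr e^{-H/T}<\infty$ for all $T>0$ and all chemical potentials. Consequently the Gibbs state has a finite kinetic energy and finite moments of $\cN$, and it minimizes $\cF$. At $T=0$ we take a ground state with fixed particle numbers.
\end{proof}

\end{document}
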